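\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\title{Constructions of asymptotically perfect coverings\\ over arbitrary alphabets and graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a graph $H$, let $\gamma_R(H^n)$ be the smallest number of balls of radius $R$ that cover the Cartesian power $H^n$. When $H$ is the complete graph on $q$ vertices, this is the minimum size of a $q$-ary covering code. A central question about such codes is whether the sphere-covering bound is asymptotically tight for fixed $q$ and $R$. Kabatyanskii and Panchenko proved this in 1988 for $R=1$ and $q$ a prime power. For other alphabets it has remained open even when $R=1$.

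We show that the answer is yes for every alphabet and every radius, and that no algebraic structure or symmetry is needed: if $H$ is any graph with $q$ vertices and average degree $d>0$, then
$\gamma_R(H^n)=(1+o(1))\,R!\,q^n/(dn)^R$ as $n\to\infty$. The same construction shows that the Tur\'an density $t(r+R,r)$ is $(1+o(1))/\binom{r+R}{R}$ as $r\to\infty$. In both results the relative error is at most a negative power of a logarithm.
\end{abstract}

\section{Introduction}

Let $H$ be a finite graph with vertex set $V$. Its \emph{Cartesian power} $H^n$ is the graph on the set $V^n$ of \emph{words} in which $x$ and $y$ are adjacent if they differ in exactly one position $i$ and $\{x_i,y_i\}$ is an edge of $H$. An \emph{$R$-covering} of a graph is a set $C$ of vertices such that every vertex is within distance $R$ of $C$. Let $\gamma_R$ denote the smallest size of an $R$-covering; thus $\gamma_1$ is the domination number.

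If $H$ is the complete graph on $q$ vertices, then $R$-coverings of $H^n$ are the $q$-ary \emph{covering codes} of length $n$ and radius $R$, and $\gamma_R(H^n)$ is usually denoted by $K_q(n,R)$. The \emph{sphere-covering bound} states that
\[
 \mu_q(n,R):=\frac{K_q(n,R)}{q^n}\,\sum_{i=0}^R\binom ni(q-1)^i\ \ge\ 1.
\]
The standard reference is the book of Cohen, Honkala, Litsyn and Lobstein~\cite{CHLL}, whose Chapter~12 discusses the long-standing question whether $\mu_q(n,R)\to1$ as $n\to\infty$.

For $R=1$ and a prime power $q$, Hamming codes attain the bound for infinitely many $n$, and Kabatyanskii and Panchenko~\cite{KP} proved that $\mu_q(n,1)\to1$. For $q=R=2$, the density tends to $1$ along a sparse sequence of lengths, see Etzion and Greenberg~\cite{EG}. For general $R$, Krivelevich, Sudakov and Vu~\cite{KSV} showed that $\limsup_n\mu_q(n,R)=O(R\ln R)$. The asymptotically perfect constructions rely on arithmetic in a field whose order is tied to $q$. To our knowledge, the question was not settled for any $q$ that is not a prime power; the first such case is $q=6$ and $R=1$.

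We answer it in full. Throughout the paper, let
\[
 c_R:=\frac1{(R+1)(7R+4)}.
\]

\begin{theorem}\label{th:codes}
For all fixed integers $q\ge2$ and $R\ge1$, we have $\mu_q(n,R)=1+O((\ln n)^{-c_R})$ as $n\to\infty$.
\end{theorem}

This is a special case of our main result, where $H$ need not be vertex-transitive, regular or connected.

\begin{theorem}\label{th:main}
Fix an integer $R\ge1$ and a graph $H$ with $q$ vertices and average degree $d>0$. Then
\[
 \gamma_R(H^n)=\left(1+O\big((\ln n)^{-c_R}\big)\right)\frac{R!\,q^n}{(dn)^R},\qquad\text{as $n\to\infty$.}
\]
In particular, the domination number of $H^n$ is $(1+o(1))\,q^n/(dn)$.
\end{theorem}

The freedom to choose $H$ gives results for spaces that are not themselves powers of a fixed finite graph. Here are two examples.

\begin{corollary}\label{cr:other}
Fix $R\ge1$ and let $n\to\infty$.
\begin{enumerate}
\item[(a)] The lattice $\mathbb Z^n$ has a periodic covering by $\ell_1$-balls of radius $R$ with density $1+o(1)$.
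\item[(b)] The Cayley graph of the symmetric group on $n$ letters generated by adjacent transpositions (that is, the Kendall $\tau$ metric) satisfies $\gamma_R=(1+o(1))\,R!\,n!/n^R$.
\end{enumerate}
\end{corollary}

Our starting point was the paper of Pikhurko~\cite{Pikhurko} on a closely related covering problem. For $n\ge s>r$, a \emph{Tur\'an $(n,s,r)$-system} is a family of $r$-subsets of $[n]:=\{1,\dots,n\}$ such that every $s$-subset of $[n]$ contains one of them. Let $T(n,s,r)$ be the smallest size of such a family. The ratio $T(n,s,r)/\binom nr$ is non-decreasing in $n$, and its limit $t(s,r)$ is the \emph{Tur\'an density}. Counting gives $t(r+R,r)\ge1/\binom{r+R}R$. For fixed $R$, Frankl and R\"odl~\cite{FR} matched this up to a factor $O(\ln r)$, and de Caen~\cite{Decaen} conjectured that $r\cdot t(r+1,r)\to\infty$. Pikhurko~\cite{Pikhurko} disproved the conjecture by showing that a constant factor $O(R\ln (R+1))$ suffices, and asked whether $t(r+1,r)=(1+o(1))/r$. Liu and Pikhurko~\cite{LP} treated growing $R$. Gao, Kuang, Pikhurko and Wang~\cite{GKPW} lowered the factor to $4$ for $R=1$ and to $8$ for $R=2$. The lemma behind Theorem~\ref{th:main} applies to this problem as well.

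\begin{theorem}\label{th:turan}
For every fixed integer $R\ge1$, we have
\[
 t(r+R,r)=\frac{1+O((\ln r)^{-c_R})}{\binom{r+R}{R}},\qquad\text{as $r\to\infty$.}
\]
\end{theorem}

\section{Proofs}

The main task is to cover almost all words with almost no waste. The remaining words are then handled by the recursion of~\cite{Pikhurko}, which descends from~\cite{CEK,KSV,LRSY}.

We proceed in many rounds, each covering a small proportion of the words, as in R\"odl's nibble~\cite{Rodl}. The usual nibble does not apply here: a ball has about $n^R$ points, so we cannot expect to find balls that miss everything covered earlier. To get around this, we split the positions into a bounded number of blocks. A checksum assigns to almost every word a list of disjoint teams of $R$ blocks, and in round $\ell$ the word may move only in the blocks of its $\ell$-th team. We arrange that the outcome of earlier rounds is unaffected by which move the current team makes. A potential codeword therefore has to check only a bounded number of conditions to know that almost all of its ball is still uncovered.

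The idea of letting a codeword inspect competitors that live in another part of the word appears, for two parts, in~\cite{GKPW}. Our use of the lines through the origin of a finite plane comes from the Hamming code of redundancy two and its blow-ups, see Blokhuis and Lam~\cite{BL}. The finite field that we use is auxiliary and has no relation to the size of the alphabet.

We need some definitions. Let $H$ be a graph on $V$ with $a\ge1$ edges, and let $[n]$ be partitioned into \emph{blocks} $I_1,\dots,I_k$. A \emph{type} is a pair $m=(j,e)$, where $j\in[k]$ and $e$ is an edge of $H$; we say that $m$ \emph{uses} block $j$. An \emph{$L$-rule} assigns to every word $x\in V^n$ and every type $m=(j,e)$ a set
\[
 P_m(x)\subseteq\{i\in I_j: x_i\in e\}
\]
which has size $L$ or $0$ and depends only on the restriction of $x$ to $I_j$. A word $x$ is \emph{rich} if all the sets $P_m(x)$ are non-empty.

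A \emph{team} is a set of $R$ types that use distinct blocks. A \emph{move} $z$ of a team $S$ at $x$ is a choice of one position from $P_m(x)$ for every $m\in S$. It produces the word $x^z$ in which, for each $m=(j,e)\in S$, the symbol in the chosen position is replaced by the other endpoint of $e$. Clearly, $x^z$ is at distance $R$ from $x$ in $H^n$.

\begin{lemma}\label{lm:main}
For all integers $R,a\ge1$ there is $K$ such that, for every $\e\in(0,1/8]$, there is an integer $k\le K\e^{-7}$ with the following property. Let $H$ be a graph on $V$ with $a$ edges and let $L\ge\exp(K\e^{-7R-3})$ be an integer. Then for every $n$, every partition of $[n]$ into $k$ blocks and every $L$-rule, there is a random set $C\subseteq V^n$ such that
\begin{enumerate}
\item[(i)] $\P(y\in C)\le(1+3\e)\,R!/(akL)^R$ for every word $y$;
\item[(ii)] for every rich word $x$, with probability at least $1-8\e$ there is a move $z$ of some team at $x$ with $x^z\in C$.
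\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: parameters.} Let $h:=\lceil\e^{-2}\rceil$ and $t:=hR$. Let $Q$ be the least power of $2$ with $Q\ge\e^{-2}$, and let $\F$ be the field with $Q$ elements.

A \emph{support} is a set of $t$ types that use distinct blocks. With $k$ blocks there are $N(k):=\binom kta^t$ supports. Put $k_0:=\lceil2Qt^2/\e\rceil$. We have $N(2k_0)\ge2N(k_0)$ and $N(k+1)\le(1+\e)N(k)$ for $k\ge k_0$. By considering the first $k$ at which $N(k)$ reaches the least power of $2$ exceeding $N(k_0)\ge Q$, we find $k\in(k_0,2k_0]$ and an integer $b\ge0$ such that $N:=N(k)$ satisfies
\begin{equation}\label{eq:N}
 2^bQ\le N\le(1+\e)\,2^bQ.
\end{equation}
Fix this $k$, and note that $k=O(\e^{-7})$.

A \emph{list} is a sequence $\tau=(S_1,\dots,S_h)$ of teams whose union, denoted by $T(\tau)$, is a support. Each support carries $M:=t!/(R!)^h$ lists. A \emph{template of round $\ell$} is a list with its $\ell$-th entry erased:
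\[
 \pi=(S_1,\dots,S_{\ell-1},*,S_{\ell+1},\dots,S_h).
\]
A team $S$ \emph{fits} $\pi$ if it uses none of the blocks used by $\pi$. In this case $\pi[S]$ denotes the list obtained by putting $S$ in place of $*$. Every template is fitted by exactly $D$ teams, where
\begin{equation}\label{eq:D}
 D:=\binom{k-t+R}{R}a^R\ge(1-\e)\frac{(ak)^R}{R!}.
\end{equation}
Hence the total number of templates, over all rounds, is $hNM/D$. Put $B:=(QM/\e)^D$. Since $D=O(\e^{-7R})$ and $\ln (QM/\e)=O(\e^{-3})$, we can choose $K=K(R,a)$ so that the assumption on $L$ implies
\begin{equation}\label{eq:L}
 L\ge RB^2/\e^2.
\end{equation}

\medskip\noindent\emph{Step 2: good supports.} Given maps $g_1,\dots,g_k:V\to\F_2^b$, put $c(m):=g_j(u)+g_j(v)$ for a type $m=(j,\{u,v\})$. For a team, support or template, let $c(\cdot)$ be the sum of $c(m)$ over all its types.

We claim that one can choose these maps, and a family of at least $(1-3\e)N$ \emph{good} supports, so that for every $c\in\F_2^b$ there are at most $Q$ good supports $T$ with $c(T)=c$, and no two of them use a common block.

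Choose all the values $g_j(v)$ independently and uniformly. Distinct supports correspond to distinct non-zero $\F_2$-linear combinations of these values, so the variables $c(T)$ are uniform and pairwise independent. Put $\nu:=N/2^b\in[Q,(1+\e)Q]$. A given support shares a block with at most $t^2N/k$ supports. Thus the expected number of supports that share a block with another support having the same value of $c$ is at most $N\nu t^2/k\le\e N$. Discard them. Next, the number of supports with a given value of $c$ has mean $\nu$ and variance at most $\nu$, so its expected excess over $Q$ is at most $\sqrt\nu+\nu-Q\le2\e\nu$. Discarding the excess for every $c$ removes at most $2\e N$ further supports in expectation. This proves the claim, and we fix such a choice.

Assign to every good support $T$ a line $\Lambda_T\subseteq\F^2$ through the origin, so that good supports with the same value of $c$ receive distinct lines. This is possible as there are $Q+1$ lines. If $T$ is not good, put $\Lambda_T:=\F^2$.

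\medskip\noindent\emph{Step 3: the checksum.} Let $\Omega:=\F_2^{\mathbb N}$ be equipped with its uniform probability measure $|\cdot|$. We add elements of $\Omega$ coordinatewise. When comparing an element of $\Omega$ with a real number, we read it as the binary expansion of a number in $[0,1]$. For each support $T$, fix a measurable map $o_T$ from $\Omega$ to the lists with support $T$ which takes each value with probability $1/M$.

Let $\Gamma$ be the product group whose elements $\gamma$ have the following \emph{components}:
\begin{itemize}
\item $\gamma^{*}\in\F_2^b$;
\item $\gamma^c\in\F^2$ for every $c\in\F_2^b$;
\item $\gamma^{T,\ell}\in\Omega$ for every support $T$ and every $\ell\in\{0,\dots,h\}$.
\end{itemize}
Note that $\gamma+\gamma=0$ for all $\gamma\in\Gamma$. For a support $T$, define the homomorphism
\[
 \kappa_T(\gamma):=\big(\gamma^{c(T)}+\Lambda_T,\ \gamma^{T,0},\dots,\gamma^{T,h}\big)\in(\F^2/\Lambda_T)\times\Omega^{h+1}.
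\]

Independently for every position $i$, say $i\in I_j$, choose a random map $\varphi_i:V\to\Gamma$ as follows. Put $\varphi_i(v)^{*}:=g_j(v)$. Choose the remaining components of the values of $\varphi_i$ uniformly, subject to the conditions
\begin{equation}\label{eq:constraint}
 \kappa_T(\varphi_i(u))=\kappa_T(\varphi_i(v))\quad\text{for every support $T$ and every type $(j,\{u,v\})\in T$.}
\end{equation}
By Step~2, each component is affected by at most one non-trivial condition in~\eqref{eq:constraint}. Explicitly, different components are sampled independently. In a component with a condition on $\{u,v\}$, the values on $V\setminus\{v\}$ are independent and uniform. The value at $v$ is the value at $u$, plus an independent uniform element of $\Lambda_T$ in the case of the component $c(T)$.

For a type $m=(j,\{u,v\})$ and $i\in I_j$, call $\lambda:=\varphi_i(u)+\varphi_i(v)$ the \emph{label} of $(i,m)$. Its components are independent and $\lambda^{*}=c(m)$. Moreover,
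\begin{equation}\label{eq:label}
 \kappa_T(\lambda)=0\ \text{ if }m\in T,\qquad\text{and}\qquad \kappa_T(\lambda)\text{ is uniform if }m\notin T.
\end{equation}
Let us check the second statement. Any edge other than $\{u,v\}$ misses $u$ or $v$, so a condition imposed on another edge leaves the corresponding component of $\lambda$ uniform. Thus the components $\lambda^{T,\ell}$ are uniform. If $T$ is good, then $\lambda^{c(T)}$ is uniform either on $\F^2$, or on the line $\Lambda_{T'}$ of a good support $T'\ni m$ with $c(T')=c(T)$. In the latter case $\Lambda_{T'}\ne\Lambda_T$. So in both cases $\lambda^{c(T)}$ is uniform modulo $\Lambda_T$.

Finally, take an independent uniform $\sigma_0\in\Gamma$ and define the \emph{checksum}
\[
 \sigma(x):=\sigma_0+\sum_{i=1}^n\varphi_i(x_i).
\]
For each fixed $x$, it is uniform and independent of the maps $\varphi_i$. If $z$ is a move at $x$ and $\lambda_z$ is the sum of its $R$ labels, then $\sigma(x^z)=\sigma(x)+\lambda_z$.

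\medskip\noindent\emph{Step 4: the set $C$.} For a list $\tau$ with support $T$, define
\[
 \chi_\tau(\gamma):=M\cdot[\F^2:\Lambda_T]\cdot\one\big[\gamma^{c(T)}\in\Lambda_T\text{ and }o_T(\gamma^{T,0})=\tau\big],
\]
where the index $[\F^2:\Lambda_T]$ is $Q$ if $T$ is good and $1$ otherwise. This is a function of $\kappa_T(\gamma)$, and it has mean $1$ when $\kappa_T(\gamma)$ is uniform.

Fix a word $x$ and the maps $\varphi_i$. By induction on $\ell$, we define sets $U_{\tau,\ell}\subseteq\Gamma$ for all lists $\tau$, and sets $A_\pi\subseteq\Gamma$ for all templates $\pi$ of round $\ell$. Informally, $U_{\tau,\ell}$ consists of the checksums that are still uncovered before round $\ell$, and $A_\pi$ consists of the checksums accepted in round $\ell$.

Put $U_{\tau,1}:=\Gamma$. Suppose that $\ell\in[h]$ and that all the sets $U_{\tau,\ell}$ are defined. With $T=T(\tau)$, let $f_{\tau,\ell}(\gamma)$ be the probability that $\gamma$ lies in $U_{\tau,\ell}$ after its components $\gamma^{T,1},\dots,\gamma^{T,h}$ are resampled uniformly. Put
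\[
 \psi_{\tau,\ell}(\gamma):=\begin{cases}\one[\gamma\in U_{\tau,\ell}]/f_{\tau,\ell}(\gamma),&\text{if }f_{\tau,\ell}(\gamma)\ge\e,\\ 1,&\text{otherwise.}\end{cases}
\]
The average of $\psi_{\tau,\ell}$ over the components $\gamma^{T,1},\dots,\gamma^{T,h}$ is always $1$. For a template $\pi$ of round $\ell$, let $S$ range over the teams that fit $\pi$ and put
\begin{gather*}
 W_\pi(\gamma):=\prod_S\chi_{\pi[S]}(\gamma)\,\psi_{\pi[S],\ell}(\gamma),\qquad
 \theta_\pi(\gamma):=\sum_S\gamma^{T(\pi[S]),\ell}\in\Omega,\\
 A_\pi:=\{\gamma:\theta_\pi(\gamma)<\rho\,W_\pi(\gamma)\},\qquad\text{where }\rho:=\frac1{hQML^R}.
\end{gather*}
We have $W_\pi\le B$, so $\rho W_\pi\le1$ by~\eqref{eq:L}. For a list $\tau=(S_1,\dots,S_h)$, let $\pi$ be the template obtained by erasing $S_\ell$, and put
\[
 U_{\tau,\ell+1}:=\{\gamma\in U_{\tau,\ell}:\ \gamma+\lambda_z\notin A_\pi\text{ for every move $z$ of $S_\ell$ at $x$}\}.
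\]
This completes the induction. We define $f_{\tau,h+1}$ in the same way as the other $f_{\tau,\ell}$. Writing $A_\pi(x)$ to show the dependence on the word, we let
\[
 C:=\{y\in V^n:\ \sigma(y)^{*}=c(\pi)\text{ and }\sigma(y)\in A_\pi(y)\text{ for some template }\pi\}.
\]

The construction has the following three properties.
\begin{enumerate}
\item[(P1)] The set $U_{\tau,\ell}$, and the set $A_\pi$ and function $W_\pi$ for a template of round $\ell$, depend on $x$ and on the maps $\varphi_i$ only through the sets $P_m(x)$ with $m\in S_1\cup\dots\cup S_{\ell-1}$ and the labels of their positions.
\item[(P2)] Whether $\gamma\in U_{\tau,\ell}$ depends on $\gamma$ only through the values $\kappa_T(\gamma)$ with $T\supseteq S_\ell\cup\dots\cup S_h$, and does not depend on any component $\gamma^{T,\ell'}$ with $\ell'\ge\ell$. The same holds for $f_{\tau,\ell}$ and $\psi_{\tau,\ell}$.
\item[(P3)] If $S\ne S'$ both fit a template $\pi$ of round $\ell$, then $\chi_{\pi[S]}\,\psi_{\pi[S],\ell}$ does not depend on the components $\gamma^{T(\pi[S']),\ell'}$ for any $\ell'$.
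\end{enumerate}
Property (P1) is immediate by induction on $\ell$. So is (P2). Indeed, if it holds for $\ell$, then membership in $A_\pi$ depends only on the values $\kappa_T(\gamma)$ with $T\supseteq S_{\ell+1}\cup\dots\cup S_h$, and on no component $\gamma^{T,\ell'}$ with $\ell'>\ell$. Translating by a fixed $\lambda_z$ preserves this, since each $\kappa_T$ is a homomorphism. Property (P3) follows from (P2) because $S\not\subseteq T(\pi[S'])$.

\begin{claim}\label{cl:mean}
Let $\pi$ be a template of round $\ell$, fix the data mentioned in (P1), and let $\mathcal S$ be a set of teams that fit $\pi$. Let $\gamma\in\Gamma$ be random with independent components, and suppose that $\kappa_{T(\pi[S])}(\gamma)$ is uniform for every $S\in\mathcal S$. Then
\[
 \E\prod_{S\in\mathcal S}\chi_{\pi[S]}(\gamma)\,\psi_{\pi[S],\ell}(\gamma)=1.
\]
\end{claim}

To see this, first average over the components $\gamma^{T(\pi[S]),\ell'}$ with $S\in\mathcal S$ and $\ell'\ge1$. The factors $\chi$ do not depend on them. By (P3), the factors $\psi$ depend on disjoint sets of them, and each has average $1$. It remains to average $\prod_S\chi_{\pi[S]}$. The supports $T(\pi[S])$ are distinct and, as $h\ge2$, they all use a common block. Hence the good ones among them have distinct values of $c$. So the factors $\chi_{\pi[S]}$ depend on disjoint sets of components, and each has mean $1$. This proves the claim.

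\medskip\noindent\emph{Step 5: proof of (i).} Fix $y$ and condition on the maps $\varphi_i$, so that $\gamma:=\sigma(y)$ is still uniform. For each template $\pi$, the variables $\g{}\gamma^{*}$, $\theta_\pi(\gamma)$ and $W_\pi(\gamma)$ are independent by (P2), and the first two are uniform. By Claim~\ref{cl:mean}, the template $\pi$ puts $y$ into $C$ with probability $2^{-b}\rho\,\E W_\pi=2^{-b}\rho$. Summing over all templates and using~\eqref{eq:N} and~\eqref{eq:D}, we obtain
\[
 \P(y\in C)\le\frac{hNM}{D}\cdot\frac{2^{-b}}{hQML^R}\le\frac{1+\e}{DL^R}\le(1+3\e)\frac{R!}{(akL)^R}.
\]

\medskip\noindent\emph{Step 6: proof of (ii).} Fix a rich word $x$ and let $\gamma:=\sigma(x)$. For a list $\tau$ with good support $T$, say that $\gamma$ \emph{selects} $\tau$ if
\[
 \gamma^{*}=c(T),\qquad\gamma^{c(T)}\in\Lambda_T\setminus\{0\},\qquad o_T(\gamma^{T,0})=\tau.
\]
These events are pairwise disjoint. Their total probability is at least
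\[
 (1-3\e)N\cdot2^{-b}\cdot\frac{Q-1}{Q^2}\ge1-4\e.
\]
Condition on all components of $\gamma$ other than $\gamma^{T,1},\dots,\gamma^{T,h}$, with values for which $\gamma$ selects $\tau=(S_1,\dots,S_h)$, where $T=T(\tau)$. The maps $\varphi_i$ keep their distribution.

Suppose that $\gamma\notin U_{\tau,h+1}$. Then there are a round $\ell$ and a move $z$ of $S_\ell$ such that $\sigma(x^z)\in A_\pi(x)$, where $\pi$ is $\tau$ with $S_\ell$ erased. The move does not change the blocks used by $S_1,\dots,S_{\ell-1}$, so $A_\pi(x)=A_\pi(x^z)$ by (P1). Also $\sigma(x^z)^{*}=c(T)+c(S_\ell)=c(\pi)$. Hence $x^z\in C$. Writing $f_\ell:=f_{\tau,\ell}(\gamma)$, it is therefore enough to prove that
\begin{equation}\label{eq:aim}
 \E f_{h+1}\le4\e,
\end{equation}
where the expectation is over the maps $\varphi_i$. Note that $1=f_1\ge f_2\ge\dots\ge f_{h+1}$.

Fix $\ell\in[h]$ and let $\pi$ be $\tau$ with $S_\ell$ erased. Condition further on the maps $\varphi_i$ for all positions $i$ in the blocks used by $S_1,\dots,S_{\ell-1}$. By (P1), this determines $U_{\tau,\ell}$, $f_\ell$ and the function $W_\pi$. The $RL$ labels of the pairs $(i,m)$ with $m\in S_\ell$ and $i\in P_m(x)$ are still independent. Suppose that $f_\ell\ge\e$.

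For each of the $L^R$ moves $z$ of $S_\ell$ at $x$, put
\[
 w_z:=\prod_{S\ne S_\ell}\chi_{\pi[S]}(\gamma+\lambda_z)\,\psi_{\pi[S],\ell}(\gamma+\lambda_z)\in[0,B],
\]
where $S$ ranges over the other teams that fit $\pi$. By (P3), $w_z$ does not depend on $\gamma^{T,1},\dots,\gamma^{T,h}$. For each such $S$, some type $m\in S_\ell$ lies outside $T(\pi[S])$, so $\kappa_{T(\pi[S])}(\gamma+\lambda_z)$ is uniform by~\eqref{eq:label}. Thus Claim~\ref{cl:mean} gives $\E w_z=1$. Moves with no common position give independent variables $w_z$, and the proportion of ordered pairs of moves with a common position is at most $R/L$. By~\eqref{eq:L}, the average $Z:=L^{-R}\sum_zw_z$ satisfies
\begin{equation}\label{eq:Z}
 \E Z=1\qquad\text{and}\qquad\operatorname{Var}Z\le RB^2/L\le\e^2.
\end{equation}

By~\eqref{eq:label} and (P2), adding $\lambda_z$ to $\gamma$ changes neither $\chi_\tau$ nor $\psi_{\tau,\ell}$. Hence, whenever $\gamma\in U_{\tau,\ell}$, we have
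\[
 \rho\,W_\pi(\gamma+\lambda_z)=\rho\cdot\frac{QM}{f_\ell}\cdot w_z=\frac{w_z}{hf_\ell L^R}.
\]
Also $\theta_\pi(\gamma+\lambda_z)=\gamma^{T,\ell}+\xi_z$, where $\xi_z$ does not depend on $\gamma^{T,1},\dots,\gamma^{T,h}$. Thus, for $\gamma\in U_{\tau,\ell}$, we have $\gamma+\lambda_z\in A_\pi$ exactly when $\gamma^{T,\ell}$ lies in
\[
 J_z:=\Big\{\omega\in\Omega:\ \omega+\xi_z<\frac{w_z}{hf_\ell L^R}\Big\}.
\]
Membership in $U_{\tau,\ell}$ does not depend on $\gamma^{T,\ell}$. Therefore, by the Bonferroni inequality,
\begin{equation}\label{eq:drop}
 f_\ell-f_{\ell+1}=f_\ell\,\Big|\bigcup_zJ_z\Big|\ge\frac Zh-f_\ell\sum_{z\ne z'}|J_z\cap J_{z'}|.
\end{equation}

Take distinct moves $z,z'$, and a type $m\in S_\ell$ for which they choose different positions. Let $i$ be the position chosen by $z$. Since $k>t$, some team $S$ with $m\notin S$ fits $\pi$. The component $(T(\pi[S]),\ell)$ of the label of $(i,m)$ is uniform and is a summand of $\xi_z$. It has no effect on $\xi_{z'}$ and, by (P2), none on $w_z$ or $w_{z'}$. Averaging over this component translates $J_z$ uniformly, so $\E|J_z\cap J_{z'}|=\E\big(|J_z|\,|J_{z'}|\big)$. By~\eqref{eq:Z}, it follows that
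\[
 \E\sum_{z\ne z'}|J_z\cap J_{z'}|\le\frac{\E Z^2}{(hf_\ell)^2}\le\frac2{(hf_\ell)^2}.
\]
Put $\Delta_\ell:=|Z-1|/h+f_\ell\sum_{z\ne z'}|J_z\cap J_{z'}|$. Then $f_\ell-f_{\ell+1}\ge1/h-\Delta_\ell$ by~\eqref{eq:drop}, while
\[
 \E\Delta_\ell\le\frac\e h+\frac2{h^2\e}\le\frac{3\e}h.
\]

Set $\Delta_\ell:=0$ when $f_\ell<\e$. If $f_\ell<\e$ for some $\ell\in[h]$, then $f_{h+1}<\e$. Otherwise, summing over the rounds gives $f_{h+1}\le\sum_\ell\Delta_\ell$. In both cases $f_{h+1}\le\e+\sum_\ell\Delta_\ell$. Taking expectations proves~\eqref{eq:aim} and finishes the proof of the lemma.
\end{proof}

Both applications of Lemma~\ref{lm:main} lead to the same recursion. For large $n$, define
\[
 \e_n:=(\ln n)^{-1/(7R+4)},\qquad\eta_n:=\e_n^{1/(R+1)}=(\ln n)^{-c_R},\qquad n':=\lceil\eta_nn\rceil.
\]
Note that $\e_n(n/n')^R\le\eta_n$. Also, for $\e=\e_n$, both $k$ and the lower bound required of $L$ in Lemma~\ref{lm:main} are $n^{o(1)}$.

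\begin{lemma}\label{lm:rec}
If non-negative reals $\mu(1),\mu(2),\dots$ satisfy $\mu(n)\le1+O(\eta_n)(1+\mu(n'))$ as $n\to\infty$, then $\mu(n)\le1+O(\eta_n)$.
\end{lemma}

\begin{proof}
For all large $n$ we have $1\le n'<n$ and $\mu(n)\le2+\mu(n')/2$. By induction, the sequence is bounded. Now apply the hypothesis once more.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We start with the lower bound. Call a word \emph{typical} if every symbol occurs in it $n/q\pm n^{2/3}$ times. By Chebyshev's inequality, all but an $O(n^{-1/3})$ proportion of words are typical. A word $y$ within distance $R$ of a typical word has degree at most $dn+O(n^{2/3})$. The ball of radius $R$ around $y$ contains at most $\deg(y)^R/R!$ words that differ from $y$ in exactly $R$ positions, and $O(n^{R-1})$ other words. So at least $(1-O(n^{-1/3}))\,R!\,q^n/(dn)^R$ balls are needed just to cover the typical words.

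For the upper bound, let $n$ be large, $\e:=\e_n$ and $p:=n-n'$. Take $k$ from Lemma~\ref{lm:main} for $a=dq/2$, and split $[p]$ into $k$ blocks that are as equal as possible. Put
\[
 L:=\Big\lfloor(1-\e)\,\frac2q\,\Big\lfloor\frac pk\Big\rfloor\Big\rfloor=n^{1-o(1)},
\]
so that $akL=(1-O(\e))\,dp$. For $m=(j,e)$, let $P_m(x)$ consist of the first $L$ positions $i\in I_j$ with $x_i\in e$ if there are at least $L$ of them, and let it be empty otherwise. By Chebyshev's inequality and the union bound, a uniformly random word in $V^p$ is rich with probability at least $1-\e$.

Let $C\subseteq V^p$ be the random set given by Lemma~\ref{lm:main}, and let $X\subseteq V^p$ be the set of words at distance more than $R$ from $C$. Then
\[
 \E|C|\le(1+O(\e))\,\frac{R!\,q^p}{(dp)^R}\qquad\text{and}\qquad\E|X|\le9\e q^p.
\]
If $C'$ is a smallest $R$-covering of $H^{n'}$, then $(C\times V^{n'})\cup(X\times C')$ is an $R$-covering of $H^n$. Taking expectations, we see that $\mu(n):=\gamma_R(H^n)\,(dn)^R/(R!\,q^n)$ satisfies
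\[
 \mu(n)\le(1+O(\e))\Big(\frac np\Big)^R+9\e\Big(\frac n{n'}\Big)^R\mu(n')\le1+O(\eta_n)(1+\mu(n')).
\]
The result follows from Lemma~\ref{lm:rec}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:codes}]
Apply Theorem~\ref{th:main} to the complete graph on $q$ vertices, for which $d=q-1$. A Hamming ball of radius $R$ has $(1+O(1/n))\,((q-1)n)^R/R!$ points.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cr:other}]
For (a), let $H$ be the cycle on $\mathbb Z_5$, so that $d=2$. The preimage in $\mathbb Z^n$ of an $R$-covering of $H^n$ is a periodic covering by $\ell_1$-balls. Each such ball has $(1+o(1))(2n)^R/R!$ points, so Theorem~\ref{th:main} gives density $1+o(1)$.

For (b), the lower bound holds because each ball has $(1+o(1))\,n^R/R!$ elements. For the upper bound, fix an integer $s\ge2$ and let $H$ be the corresponding Cayley graph on $s$ letters, which is $(s-1)$-regular. Keep only the transpositions that act inside one of $\lfloor n/s\rfloor$ disjoint intervals of length $s$. The resulting spanning subgraph is a disjoint union of copies of $H^{\lfloor n/s\rfloor}$. By Theorem~\ref{th:main}, it has an $R$-covering of size at most $\big((s/(s-1))^R+o(1)\big)\,R!\,n!/n^R$. Since $s$ is arbitrary, the claim follows.
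\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:turan}]
The lower bound is the counting bound. For the upper bound, let $r$ be large and $n\ge r+R$. Put $\e:=\e_r$ and $p:=r-r'$.

Identify subsets of $[n]$ with words over $V=\{0,1\}$, and let $H$ be the single edge on $V$. Take $k$ from Lemma~\ref{lm:main} for $a=1$, and put $L:=\lfloor(1-\e)p/k\rfloor$. Place the elements of $[n]$ into $k$ blocks independently and uniformly at random. For a set $x$ and the unique type $m$ that uses block $j$, let $P_m(x)$ consist of the $L$ smallest elements of $x\cap I_j$ if there are at least $L$ of them, and let it be empty otherwise. Every move deletes $R$ elements. By Chebyshev's inequality, each fixed $p$-set is rich with probability at least $1-\e$.

Apply Lemma~\ref{lm:main} conditionally on the partition, and keep only the members of $C$ of size $p-R$. In the resulting random family $G_0$, each $(p-R)$-set is present with probability at most $(1+O(\e))\,R!/p^R$. Each $p$-set contains a member of $G_0$ with probability at least $1-9\e$.

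We now complete $G_0$ as in~\cite{Pikhurko}. Let $G$ consist of the following $r$-sets.
\begin{itemize}
\item Every $r$-set whose $p-R$ smallest elements form a member of $G_0$.
\item For each $p$-set $Y$ containing no member of $G_0$, the sets $Y\cup Y'$, where $Y'$ ranges over a smallest Tur\'an $(n-\max Y,r'+R,r')$-system on the elements above $\max Y$. This system is taken to be empty if $n-\max Y<r'+R$.
\end{itemize}
Take an $(r+R)$-set $X$, and let $Y$ consist of its $p$ smallest elements. If $Y$ contains some $Y_0\in G_0$, then $Y_0\cup(X\setminus Y)\in G$. Otherwise, the $(r'+R)$-set $X\setminus Y$ contains one of the sets $Y'$, and $Y\cup Y'\in G$. Thus $G$ is a Tur\'an $(n,r+R,r)$-system.

The system attached to $Y$ has at most $t(r'+R,r')\binom{n-\max Y}{r'}$ members, and the sum of $\binom{n-\max Y}{r'}$ over all $p$-sets $Y$ is $\binom nr$. Hence
\[
 \frac{\E|G|}{\binom nr}\le(1+O(\e))\,\frac{R!}{p^R}+9\e\,t(r'+R,r'),
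\]
uniformly in $n$. Let $n\to\infty$ and put $\mu(r):=t(r+R,r)\binom{r+R}R$. Since $\binom{r+R}R/\binom{r'+R}R\le(r/r')^R$, we obtain $\mu(r)\le1+O(\eta_r)(1+\mu(r'))$. Lemma~\ref{lm:rec} finishes the proof.
\end{proof}

\section{Concluding remarks}

We have not tried to optimise the exponent $c_R$. The logarithm in our error terms has a clear source: a codeword must pass one test for each team that fits its template, so $L$ has to be exponential in the number of teams. It would be interesting to know whether the error in Theorem~\ref{th:main} can be made polynomially small in $n$ for every graph $H$.

For the same reason, the method says nothing when $R$ is, for example, a power of $n$ or $r$. For Tur\'an systems in that range, a gap of a factor about $R\ln R$ or more remains, see~\cite{LP}. It is natural to ask how fast $R$ may grow while the counting bound stays asymptotically tight.

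Finally, the balls in our coverings are almost disjoint only in the sense of counting. A small proportion of words is covered many times, and the construction does not yield error-correcting codes. Whether $H^n$ has asymptotically perfect \emph{packings} by balls, for a given regular graph $H$, is a question that our argument leaves open.

\begin{thebibliography}{99}
\bibitem{BL} A.~Blokhuis and C.~W.~H.~Lam, More coverings by rook domains, \emph{J. Combin. Theory Ser. A} 36 (1984), 240--244.
\bibitem{Decaen} D.~de Caen, The current status of Tur\'an's problem on hypergraphs, in \emph{Extremal Problems for Finite Sets}, Bolyai Soc. Math. Stud. 3, 1994, 187--197.
\bibitem{CHLL} G.~Cohen, I.~Honkala, S.~Litsyn and A.~Lobstein, \emph{Covering Codes}, North-Holland, 1997.
\bibitem{CEK} J.~N.~Cooper, R.~B.~Ellis and A.~B.~Kahng, Asymmetric binary covering codes, \emph{J. Combin. Theory Ser. A} 100 (2002), 232--249.
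\bibitem{EG} T.~Etzion and G.~Greenberg, Constructions for perfect mixed codes and other covering codes, \emph{IEEE Trans. Inform. Theory} 39 (1993), 209--214.
\bibitem{FR} P.~Frankl and V.~R\"odl, Lower bounds for Tur\'an's problem, \emph{Graphs Combin.} 1 (1985), 213--216.
\bibitem{GKPW} J.~Gao, P.~Kuang, O.~Pikhurko and Y.~Wang, An improved bound on the minimum size of Tur\'an $(r+1,r)$-systems, arXiv:2608.23967, 2026.
\bibitem{KP} G.~A.~Kabatyanskii and V.~I.~Panchenko, Unit sphere packings and coverings of the Hamming space, \emph{Problems Inform. Transmission} 24 (1988), 261--272.
\bibitem{KSV} M.~Krivelevich, B.~Sudakov and V.~H.~Vu, Covering codes with improved density, \emph{IEEE Trans. Inform. Theory} 49 (2003), 1812--1815.
\bibitem{LRSY} A.~Lenz, C.~Rashtchian, P.~H.~Siegel and E.~Yaakobi, Covering codes using insertions or deletions, \emph{IEEE Trans. Inform. Theory} 67 (2021), 3376--3388.
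\bibitem{LP} X.~Liu and O.~Pikhurko, A note on the minimum size of Tur\'an systems, arXiv:2501.15457, 2025.
\bibitem{Pikhurko} O.~Pikhurko, Constructions of Tur\'an systems that are tight up to a multiplicative constant, arXiv:2406.07443, 2024.
\bibitem{Rodl} V.~R\"odl, On a packing and covering problem, \emph{European J. Combin.} 6 (1985), 69--78.
\end{thebibliography}

\end{document}
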